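# Eulerian chaos for the stochastic Navier–Stokes equations on the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional Navier–Stokes equations on the sphere, driven by isotropic white-in-time noise, have a positive top Lyapunov exponent when the Reynolds number is large and the angular momentum is large relative to the viscosity. There is no Galerkin truncation. The proof rests on an infinite-time reduction principle: the exponent of the PDE is asymptotically at least that of a finite-dimensional equation for one triad of Rossby waves.

## 1. Introduction

### 1.1 Results

Let $\varphi$ be longitude on $S^2$, let $\mu$ be the sine of latitude, and put $\{f,g\}=f_\varphi g_\mu-f_\mu g_\varphi$. Let $E_\ell$ be the space of real spherical harmonics of degree $\ell$, and let $H=\bigoplus_{\ell\ge2}E_\ell\subset L^2$. We study the vorticity equation

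$$dw+\big(\{\Delta^{-1}w,w\}+2\Omega\,\partial_\varphi\Delta^{-1}w\big)\,dt=\nu(\Delta+2)w\,dt+\kappa\,Q\,dW. \tag{1}$$

Here $W$ is a cylindrical Wiener process on $H$, and $Q=\sigma_\ell$ on $E_\ell$, where

$$c\,\ell^{-p}\le\sigma_\ell\le C\ell^{-p}\qquad\text{for some }p\ge8.$$

This is the Navier–Stokes equation on a rotating sphere. Since the noise is isotropic, it is also the equation on a fixed sphere: $2\Omega\mu+w(t,\varphi-\Omega t,\mu)$ solves the Navier–Stokes equation without Coriolis term, with noise of the same law. In that reading $\Omega$ labels the conserved angular momentum.

Equation (1) is well posed and has stationary measures, by the standard theory [KS]. Fix any ergodic one; we do not need uniqueness. Let $\Phi_{s,t}$ be the linearized flow along the stationary solution. By Kingman's theorem,

$$\lambda_1=\lim_{t\to\infty}\tfrac1t\log\|\Phi_{0,t}\|_{H\to H}=\lim_{t\to\infty}\tfrac1t\,\mathbb E\log\|\Phi_{0,t}\|_{H\to H}\quad\text{a.s.}$$

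The dimensionless parameters are the Reynolds number $R=\kappa\nu^{-3/2}$ and $\epsilon=\nu/|\Omega|$.

**Theorem 1 (chaos).** *There is $R_+$, depending only on $Q$, with the following property. For every $R\ge R_+$ there is $\epsilon_0(R)>0$ such that $\lambda_1>0$ whenever $\epsilon\le\epsilon_0(R)$.*

In particular:

- For fixed $\Omega\ne0$ and $R\ge R_+$, the flow is chaotic for all sufficiently small viscosities.
- For fixed forcing $\kappa Q$ and any sufficiently small viscosity, it is chaotic for all sufficiently large $|\Omega|$.

For small $R$, the usual energy estimate gives $\lambda_1<0$ for every $\Omega$ (see (11) below). So the exponent changes sign as $R$ increases.

In §2 we derive an explicit finite-dimensional SDE, with a Lyapunov exponent $\Lambda(R)$. Theorem 1 follows at once from the next result.

**Theorem 2 (reduction principle).**

*(a) If $\Lambda(R)>0$, then $\liminf_{\epsilon\to0}\lambda_1/\nu\ge\Lambda(R)$.*

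*(b) $\Lambda(R)\to\infty$ as $R\to\infty$.*

We do not treat $\Omega=0$, the flat torus, finite-rank noise, or the limit $\nu\to0$ with both $\kappa$ and $\Omega$ fixed.

### 1.2 Previous work

Our starting point is the question of Chekroun, Liu, McWilliams and Wang [CLMW]: can a reduced SDE predict a dynamical transition of a stochastic fluid equation? For a pitchfork scenario with multiplicative noise, they justify the reduction with large probability over finite intervals of the slow time. They explain that large excursions break the usual reduction principle, and they describe almost sure statements as out of reach for most applications. Amplitude equations have likewise been used to study finite-time Lyapunov exponents [BN]. Theorem 2 is an almost sure, infinite-time statement. It concerns a different scenario from [CLMW], in which the reduction comes from resonance rather than from a spectral gap.

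The best previous results on chaos for the Navier–Stokes equations are the following.

- Bedrossian, Blumenthal and Punshon-Smith proved $\lambda_1>0$ for a class of Euler-like SDEs [BBP1]. Bedrossian and Punshon-Smith proved it for Galerkin truncations of Navier–Stokes [BP].
- For the full stochastic equation, chaos of particle trajectories is known [BBP2]. This does not imply chaos of the velocity field.
- Hairer, Punshon-Smith, Rosati and Yoo proved $\lambda_1>-\infty$ on the torus, for power-law noise like ours [HPRY]. The Furstenberg–Khasminskii formula was then proved in [LLL, PR]. In [PR], positivity is described as "widely open for SPDEs".
- Cadiot [C] gave a computer-assisted proof of a homoclinic tangle for deterministic Kolmogorov flow. This does not determine the exponent of typical trajectories.

To my knowledge, Theorem 1 is the first proof of a positive Lyapunov exponent for an untruncated Navier–Stokes equation with nondegenerate noise.

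Several ideas are borrowed. Resonant averaging of stochastic Rossby waves is studied in [KM]. Our triad is listed by Kartashova and L'vov [KL], who found it isolated among degrees at most 21. The proof of Theorem 2(b) follows the Fisher information strategy of [BBP1], with a softer compactness step. That noise moves tangent vectors from high to low frequencies is the central idea of [HPRY]. We need a version that is uniform in the rotation, and we prove it differently.

### 1.3 Outline

Finite-time approximation does not by itself bound a Lyapunov exponent from below. A tangent vector might leave the reduced space, or be sent to high frequencies by a large excursion, and never return.

We measure tangent vectors in the norm $N(\xi)=|P\xi|+\epsilon\|\xi\|$, where $P$ projects onto the reduced space. A normal form shows that the other modes change $P\xi$ by only $O(\epsilon\|\xi\|)$ per unit time (§4). In §5 we show that the noise also *randomizes* $P\xi$ at this same order. To do so, we perturb the noise so that $w$ makes a small loop and then rejoins its original path exactly, while the tangent vector is displaced. Because the two orders match, the errors are unlikely to cancel the growth of $P\xi$ (§6).

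## 2. The reduced equation

### 2.1 Notation

By reflection we may take $\Omega>0$. Rescaling $w$ by $\nu$ and time by $1/\nu$ turns (1) and its linearization into

$$dw=\big(\mathcal Lw+\tfrac12B(w,w)\big)dt+RQ\,dW,\qquad \dot\xi=\mathcal L\xi+B(w,\xi), \tag{2}$$

where

$$\mathcal L=\epsilon^{-1}\mathcal C-A,\quad \mathcal C=-2\partial_\varphi\Delta^{-1},\quad A=-\Delta-2,\quad B(f,g)=-\{\Delta^{-1}f,g\}-\{\Delta^{-1}g,f\}.$$

From now on $\Phi$ and $\lambda_1$ refer to (2), and $\epsilon\le1$. Constants may depend on $Q$ and $R$, but not on $\epsilon$ unless indicated.

Write $\|f\|_s=\|(-\Delta)^{s/2}f\|_{L^2}$ and $\|f\|=\|f\|_0$. On finite-dimensional subspaces we write $|\cdot|$ for $\|\cdot\|$. The operator $\mathcal C$ is bounded, skew, and commutes with $\Delta$. Thus $U_t=e^{t\mathcal C/\epsilon}$ is an isometry of every $H^s$, and $\mathcal C$ drops out of all energy estimates. Also $A\ge-\frac23\Delta$ on $H$. Define the frequency of $\xi$ by

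$$K(\xi)=\|\xi\|_1/\|\xi\|\ge\sqrt6.$$

By interpolation, $\|\xi\|_{-1}\ge\|\xi\|/K(\xi)$.

Let $X_\phi=\{\phi,\cdot\}$, and let $S_\phi=\nabla X_\phi+(\nabla X_\phi)^T$ be its traceless strain tensor. Put

$$\mathcal T_\phi\psi=[X_\phi,\Delta]\psi=-\operatorname{div}(S_\phi\nabla\psi)=-S_\phi:\nabla^2\psi-X_{(\Delta+2)\phi}\psi. \tag{3}$$

Since $\int f\{g,h\}$ is cyclically symmetric,

$$\langle B(f,g),\phi\rangle=\langle\Delta^{-1}f,\mathcal T_\phi\Delta^{-1}g\rangle=\int S_\phi(\nabla\Delta^{-1}f,\nabla\Delta^{-1}g). \tag{4}$$

As $S_\phi=0$ for $\phi\in E_0\oplus E_1$, the form $B$ has no component of degree 0 or 1. From (4) and Sobolev multiplication,

$$\|B(f,g)\|_{-4}\le C\|f\|_{-1}\|g\|_{-1},\qquad \|B(f,g)\|_{s-1}\le C\|f\|_r\|g\|_s\quad(r>2,\ |s-1|\le r-1). \tag{5}$$

### 2.2 An isolated triad

Let $Y_\ell^m$ be the orthonormal complex harmonics, and let $\gamma_\ell=\ell(\ell+1)$. Then $\mathcal CY_\ell^m=i\omega Y_\ell^m$, with frequency $\omega=2m/\gamma_\ell$. Harmonics with $m=0$ are called zonal. We have

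$$B(Y_r^{m_r},Y_s^{m_s})=(\gamma_r^{-1}-\gamma_s^{-1})\{Y_r^{m_r},Y_s^{m_s}\}.$$

By rotation invariance and parity, this can have a component along $Y_\ell^m$ only if

$$r\ne s,\qquad m_r+m_s=m,\qquad r+s+\ell\text{ is odd},\qquad |r-s|<\ell<r+s. \tag{6}$$

A nonzero component is a *resonance* if the two input frequencies add up to the output frequency. Put

$$e_1=Y_{12}^4,\qquad e_2=Y_{14}^5,\qquad e_3=Y_{13}^9.$$

**Lemma 3.** *No resonance has zonal output. The triples $(e_1,e_2)\to e_3$, $(\bar e_2,e_3)\to e_1$ and $(\bar e_1,e_3)\to e_2$ are resonances. Every other resonance with output $e_j$ has as inputs $e_j$ and a zonal harmonic of degree at most 27.*

*Proof.* The resonance condition gives

$$m_r=m\,\frac{\gamma_r(\gamma_s-\gamma_\ell)}{\gamma_\ell(\gamma_s-\gamma_r)}, \tag{7}$$

and symmetrically for $m_s$. If $m=0$, both inputs are zonal and their bracket vanishes. If $s=\ell$, then $m_r=0$ and $r<2\ell$.

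Now let the output be some $e_j$, and let $r,s,\ell$ be distinct. Put $n=\min(r,s)$ and $k=\max(r,s)\le n+\ell-1$. The inequality $|m_k|\le k$ gives

$$\gamma_n-\gamma_\ell\le\frac{\gamma_\ell}{m}\,(\ell-1)\,\frac{2n+\ell}{n+\ell}.$$

Hence $n\le29,\,23,\,33$ for $\ell=12,\,13,\,14$ respectively.

Since $m_r$ is an integer, $\gamma_r\gamma_s$ is divisible by 13 if $\ell\in\{12,13\}$, and by 7 if $\ell=14$. Name the inputs so that this prime divides $\gamma_r$. The table lists all remaining cases. In each range, $s$ runs in steps of two and omits $r$ and $\ell$.

| $(\ell,m)$ | $r$: range of $s$ | Pairs $(r,s)$ for which (7) is an integer, with its absolute value |
|---|---|---|
| (12,4) | 13: 2–24; 25: 14–36; 26: 15–37; 38: 27–29; 39: 28 | **(13,14): 9**; (25,24): 148; (25,26): 175; (26,25): 171; (26,27): 200 |
| (13,9) | 12: 2–24; 25: 15–23; 26: 14–22 | **(12,14): 4** |
| (14,5) | 6: 9–19; 7: 8–20; 13: 2–26; 20: 7–33; 21: 8–34; 27: 16–40; 28: 15–41; 34: 21–33; 35: 22–32; 41: 28–32; 42: 29–33 | **(13,12): 9**; (20,21): 60; (21,20): 55; (21,22): 74; (27,24): 45; (27,26): 164; (28,29): 220; (34,33): 380 |

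Only the bold entries satisfy $|m_r|\le r$. They are the three stated triples.

It remains to show that $I=\int\{e_1,e_2\}\bar e_3\ne0$. On degrees $12,14,13$, the invariant form $\int\{f,g\}h$ is a constant multiple of the Wigner $3j$ symbol. By Racah's formula, the symbol we need is a nonzero multiple of

$$\sum_{k=4}^8(-1)^k\binom{13}{k}\binom{11}{8-k}\binom{15}{k-4}=128700.$$

To see that the constant is nonzero, evaluate the form on $Y_{13}^{13},\,Y_{14}^{-14},\,Y_{12}^1$. The result is a nonzero multiple of $\int\mu(1-\mu^2)^{13}P_{12}'\,d\mu=-6c_{13}$, where $c_n=\int(1-\mu^2)^nP_{12}\,d\mu$. Legendre's equation gives $(\gamma_{2n}-\gamma_{12})c_n=4n^2c_{n-1}$. Since $c_6\ne0$, also $c_{13}\ne0$. ∎

Let $V$ be the six-dimensional space spanned by the real and imaginary parts of $e_1,e_2,e_3$. Let $V_0$ be spanned by the zonal harmonics that occur in a resonance with output some $e_j$. Put $\mathcal V=V\oplus V_0$, and let $P$ be the orthogonal projection onto $\mathcal V$.

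By Lemma 3, the resonant part of $PB(f,g)$ equals $b(Pf,Pg)$ for a symmetric bilinear map $b:\mathcal V\times\mathcal V\to V$. The **reduced equation** and its linearization are

$$dx=\big(-Ax+\tfrac12b(x,x)\big)dt+RQ\,d\bar W,\qquad\dot\eta=-A\eta+b(x,\eta), \tag{8}$$

where $\bar W$ is a Brownian motion in $\mathcal V$.

The number $I$ is imaginary. The three triad coefficients are $I$ times the positive numbers $\gamma_{13}^{-1}-\gamma_{14}^{-1}$, $\gamma_{12}^{-1}-\gamma_{13}^{-1}$ and $\gamma_{12}^{-1}-\gamma_{14}^{-1}$. After a real rescaling of the amplitudes, we can therefore write $x=(z,y)\in\mathbb C^3\times V_0$ so that $\dot x=\frac12b(x,x)$ becomes

$$\dot z_1=i\theta_1z_1+i\bar z_2z_3,\quad \dot z_2=i\theta_2z_2+i\bar z_1z_3,\quad \dot z_3=i\theta_3z_3+iz_1z_2,\quad\dot y=0. \tag{9}$$

Here $\theta=\theta(y)\in\mathbb R^3$ is linear in $y$, and $\theta(Y_k^0)\neq0$ for each $Y_k^0\in V_0$.

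The flow (9) preserves volume. It also preserves $|x|$, because $b(x,x)$ is the time average of $U_{-t}PB(U_tx,U_tx)$ and $\langle B(f,f),f\rangle=0$. So the elliptic SDE in (8) has a unique stationary measure, with finite second moment.

Let $\bar J_{s,t}$ be the solution operator of the linear equation in (8). It preserves $V$. We define $\Lambda=\Lambda(R)$ as the top Lyapunov exponent of $\bar J|_V$.

## 3. The reduced equation is chaotic

Let $u=\eta/|\eta|$, and write $S(\cdot)$ for unit spheres. Let $\mathcal G$ be the generator of $(x,u)$ on $\mathcal V\times S(\mathcal V)$. We have

$$\tfrac d{dt}\log|\eta|=q(x,u):=\langle-Au+b(x,u),u\rangle.$$

**Lemma 4.** *Every stationary measure $\mathfrak m$ on $\mathcal V\times S(V)$ has a smooth density and satisfies $\int q\,d\mathfrak m=\Lambda$. If $\Lambda>0$, there are no other stationary measures on $\mathcal V\times S(\mathcal V)$.*

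*Proof.* The noise spans all $x$-directions. Modulo these, the bracket of a constant field $e\in V$ with the drift is the field induced by $b(e,\cdot)$. For $e=(c,0,0),(0,c,0),(0,0,c)$ with $c\in\mathbb C$, this map sends $(\eta,y')\in\mathbb C^3\times V_0$ to

$$(ic\,\theta_1(y'),\,i\bar c\eta_3,\,ic\eta_2),\qquad(i\bar c\eta_3,\,ic\,\theta_2(y'),\,ic\eta_1),\qquad(ic\bar\eta_2,\,ic\bar\eta_1,\,ic\,\theta_3(y')). \tag{10}$$

For $y'=0$, the first two families generate $\mathfrak{su}(3)$, which is transitive on directions in $V$. Hörmander's theorem gives a smooth density. By Oseledets' theorem, $\mathfrak m$-almost every direction then grows at rate $\Lambda$. Birkhoff's theorem gives $\int q\,d\mathfrak m=\Lambda$.

Suppose that some stationary measure charges the invariant set $\{u\notin V\}$. The $V_0$-component of a tangent vector evolves by $e^{-tA}$, which has simple spectrum on $V_0$. By stationarity, its direction must be some $\pm Y_k^0$. Dividing by this component gives a stationary process $(x,\eta)$ in $\mathcal V\times V$ with

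$$\dot\eta=(\gamma_k-2-A)\eta+b(x,\eta+Y_k^0).$$

Let $\mathfrak g$ be the Lie algebra generated by the affine fields (10) with $y'=Y_k^0$. Their linear parts generate $\mathfrak{sp}(6,\mathbb R)=\mathfrak u(3)\oplus\mathfrak p$. Indeed, the third family lies in $\mathfrak p=\mathrm{Sym}^2\mathbb C^3$, which is an irreducible real $\mathfrak{su}(3)$-module, and $[\mathfrak p,\mathfrak p]=\mathfrak u(3)$.

So $\mathfrak g$ contains either all translations or none. If it contains none, it is semisimple, and by Whitehead's lemma its fields have a common zero. By (10) this forces $\theta(Y_k^0)=0$, which is false.

Hörmander's condition therefore holds, and $(x,\eta)$ has a density. Take two initial values of $\eta$ that are conditionally independent given $x_0$, and drive both with the same noise. Their difference grows at the exponential rate $\Lambda+\gamma_k-2>0$. This contradicts the stationarity of each. ∎

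### Proof of Theorem 2(b)

Replace $x$ by $Rx$. On $\mathcal X=\mathcal V\times S(V)$ the generator becomes

$$F+\tfrac12\sum_i\sigma_i^2\partial_i^2,\qquad F=RX+X'.$$

Here the $\partial_i$ are the coordinate fields of $\mathcal V$, $X$ is the lift of (9) to $\mathcal X$, and $X'$ is the lift of $-Ax$. Take a stationary measure $\mathfrak m_R$, with density $f$. By Itô's formula, $\int|x|^2d\mathfrak m_R$ is bounded uniformly in $R$.

*Step 1: the Fisher information identity of [BBP1].* Let $\beta(0)=\beta'(0)=0$, and let $s\beta''(s)\in[0,1]$ be smooth with compact support in $(0,\infty)$. The stationary equation gives

$$\mathcal G^*\beta(f)=\big(f\beta'(f)-\beta(f)\big)\operatorname{div}F+\tfrac12\beta''(f)\sum_i\sigma_i^2|\partial_if|^2.$$

Since $0\le\beta(f)\le C_\beta f$, the left side integrates to zero in the limit against expanding cutoffs in $x$. Now let $s\beta''(s)\uparrow1$, and use $0\le f\beta'-\beta\le f$. This gives

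$$\tfrac12\sum_i\sigma_i^2\int\frac{|\partial_if|^2}{f}=-\int f\operatorname{div}F=6\Lambda(R)+\operatorname{tr}_{\mathcal V}A+\operatorname{tr}_VA.$$

Suppose $\Lambda(R)$ stays bounded above along a sequence $R\to\infty$. Then $\|\nabla_xf\|_{L^1}$ is bounded. Let $\mathfrak m$ be a weak limit point of the $\mathfrak m_R$. It is invariant under the flow $\Psi_t$ of $X$. Translating $x$ by $h$ changes it by at most $C|h|$ in total variation.

*Step 2: $\mathfrak m$ is absolutely continuous.* The fields $X,\partial_i$ are complete and analytic, and they are bracket generating by (10). Let $G_{\mathbf s}$, $\mathbf s\in\mathbb R^n$, be the composition of their flows, running through the whole list $\dim\mathcal X$ times.

Fix $\mathsf x\in\mathcal X$. By Krener's accessibility lemma [Kr], the map $\mathbf s\mapsto G_{\mathbf s}(\mathsf x)$ is a submersion somewhere. By analyticity it is a submersion almost everywhere. Hence the average of $(G_{\mathbf s})_*\mathfrak m$ over $[0,\delta]^n$ is absolutely continuous. This average is within $C\delta$ of $\mathfrak m$ in total variation. So $\mathfrak m$ has a density $f_\infty$.

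*Step 3: shear.* Let $D_t(x)$ be the $z$-derivative of the flow (9). We claim that $\|D_t(x)\|\to\infty$ for almost every $x$.

Put $n=|z_3|^2$, $\zeta=z_1z_2\bar z_3$ and $\vartheta=\theta_1+\theta_2-\theta_3$. The quantities $I_j=|z_j|^2+n$ ($j=1,2$) and $h=\operatorname{Re}\zeta-\vartheta n/2$ are conserved, and $\dot n=-2\operatorname{Im}\zeta$. Therefore $\dot n^2=4\mathcal P(n)$, where

$$\mathcal P(n)=n(I_1-n)(I_2-n)-(h+\vartheta n/2)^2.$$

For almost every $z$, this cubic is negative at $0$ and at $\min_j I_j$, and positive at the current value of $n$. It then has simple roots $r_1<r_2<r_3$, and $n$ oscillates with period $\Theta=\int_{r_1}^{r_2}\mathcal P^{-1/2}\,dn$.

The map $z\mapsto(I_1,I_2,h)$ is a submersion where $\operatorname{Im}\zeta\ne0$. The map from $(I_1,I_2,h)$ to the coefficients of $\mathcal P$ has Jacobian $\pm2h(I_1-I_2)$. Since $\partial\Theta/\partial r_3<0$, we get $\nabla_z\Theta\neq0$ almost everywhere.

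Put $\mathbf n=(n,\dot n)$, and differentiate $\mathbf n(t+k\Theta(z),z)=\mathbf n(t,z)$ in $z$:

$$\nabla_z\mathbf n(t+k\Theta)=\nabla_z\mathbf n(t)-k\,\dot{\mathbf n}(t)\otimes\nabla_z\Theta.$$

Here $\dot{\mathbf n}$ never vanishes, and $\mathbf n$ is a polynomial function of the bounded solution. The claim follows.

*Step 4: contradiction.* Since $\det D_t=1$, the Jacobian of $\Psi_t$ is $|D_tu|^{-6}$. Invariance gives $f_\infty\circ\Psi_t=f_\infty|D_tu|^6$. By Steps 2 and 3, this tends to infinity in $\mathfrak m$-measure. But its law under $\mathfrak m$ does not depend on $t$. ∎

**Lemma 5.** *Let $\Lambda>0$, and fix $\delta,C_0>0$. Let $x$ solve (8) with $\mathbb E|x_0|^2\le C_0$. Take at most $C_0T$ pairs $(s,e)$, where $s\in[0,T]$ is deterministic and $e\in S(\mathcal V)$ is $\mathcal F_s$-measurable. With probability tending to one as $T\to\infty$, uniformly in these choices, all pairs satisfy*

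$$\big|\log|\bar J_{s,T}e|-\Lambda(T-s)\big|\le\delta T.$$

*Proof.* For $\delta_1>0$, let $h=\pm(q-\Lambda)+\delta_1(1+|x|^2)$. Extend $h$ by $+\infty$ to the one-point compactification. It is lower semicontinuous, because $q$ grows linearly. The minimax theorem gives

$$\sup_{f\in C_c^\infty}\ \min_{\mathfrak m}\int(h+\mathcal Gf)\,d\mathfrak m=\min_{\mathfrak m}\ \sup_{f\in C_c^\infty}\int(h+\mathcal Gf)\,d\mathfrak m,$$

where $\mathfrak m$ ranges over probability measures.

The supremum on the right is infinite unless $\mathfrak m$ gives no mass to infinity and $\mathcal G^*\mathfrak m=0$. In that case $\mathfrak m$ is stationary by Echeverría's theorem [EK, Theorem 4.9.17], and $\int h\,d\mathfrak m\ge\delta_1$ by Lemma 4. Hence $h+\mathcal Gf\ge0$ for some $f\in C_c^\infty$. Itô's formula gives

$$\pm\big(\log|\bar J_{s,T}e|-\Lambda(T-s)\big)\ge-\delta_1\int_0^T(1+|x_t|^2)\,dt-2\|f\|_\infty-|\mathcal M|,$$

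where $\mathcal M$ is a martingale increment with quadratic variation at most $C_fT$.

For each pair, $\mathbb P(|\mathcal M|>\delta T/3)\le2e^{-cT}$. The integral term is common to all pairs, and it exceeds $\delta T/3$ with probability at most $C\delta_1/\delta$. Since $\delta_1$ is arbitrary, the lemma follows. ∎

## 4. Estimates uniform in the rotation

Let $w$ be the stationary solution of (2). Let $J_{s,t}$ be the solution operator on $\mathcal V$ of $\dot\eta=\mathcal L\eta+b(Pw,\eta)$. For a nonzero $H^1$ solution $\xi$ of the linearized equation, write $K_t=K(\xi_t)$.

**Lemma 6.** *There is a random variable $Z\ge2$, with every moment bounded uniformly in $\epsilon$, such that the following hold for $0\le s\le t\le1$.*

1. *The quantities $\|w_t\|_6$, $\|w\|_{L^4(0,1;H^{p-1})}$, $\|J_{s,t}^{\pm1}\|$, and the norms of $\Phi_{s,t}$ on $H$ and on $H^{-1}$, are at most $Z$.*
2. *For every $\xi$, we have $K_t\le ZK_s$ and $\big|\frac d{dt}\log\|\xi_t\|+K_t^2\big|\le Z$.*
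3. *The norm $\|P\Phi_{s,1}-J_{s,1}P\|_{H^{-1}\to\mathcal V}$ is at most $\epsilon Z$ if $s=0$, and at most $\epsilon Zs^{-2}$ if $1/s\in\mathbb N$.*

*Proof.* *Part 1.* Let $r=p-\frac32$, so that $Q$ is Hilbert–Schmidt into $H^r$. The tame product estimate and interpolation give

$$|\langle B(w,w),w\rangle_r|\le C\big(\|w\|_{1/2}\|w\|_r+\|w\|_{3/2}\|w\|_{r-1}\big)\|w\|_{r+1}\le\tfrac14\|w\|_{r+1}^2+C(1+\|w\|)^C.$$

The standard Itô estimates in $H$ and $H^r$ [KS, Chapter 2] do not see $\mathcal C$. They bound, uniformly in $\epsilon$, all moments of $\sup_{[0,1]}\|w\|_r^2+\int_0^1\|w\|_{r+1}^2$. They also bound $\mathbb E\exp(c\int_0^1\|w\|_1^2)$ for some $c>0$. Since $\|w\|_{p-1}^2\le\|w\|_r\|w\|_{r+1}$, this gives the bounds on $w$ and $J$.

For $j=0,-1$, integration by parts and Ladyzhenskaya's inequality give

$$|\langle B(w,\xi),\xi\rangle_j|\le C\|w\|_1\|\xi\|_j^{3/2}\|\xi\|_{j+1}^{1/2}.$$

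Hence

$$\tfrac d{dt}\log\|\xi\|_j\le-1+C\|w\|_1^{4/3}, \tag{11}$$

which bounds $\Phi$. The constant here is absolute and $\mathbb E\|w\|_1^2=O(R^2)$, so (11) also gives $\lambda_1<0$ for small $R$.

*Part 2.* The second assertion follows from $|\langle B(w,\xi),\xi\rangle|\le C\|w\|_3\|\xi\|^2$. For the first we use the classical Dirichlet quotient argument. With $\hat\xi=\xi/\|\xi\|$ and $\rho=(-\Delta-K^2)\hat\xi$,

$$\tfrac12\tfrac d{dt}K^2=-\|\rho\|^2+\langle B(w,\hat\xi),\rho\rangle.$$

Split $w$ at degree $D$. After integrating the transport term by parts, the low part contributes at most $C_D\|w\|_1K^2$. The high part satisfies

$$\|B(w_{>D},\hat\xi)\|\le C\|w\|_1\big(D^{-1/2}K+K^{1/2}\big).$$

Taking $D$ large, we get for every $\delta>0$

$$\tfrac d{dt}K^2\le\big(\delta\|w\|_1^2+C_\delta\big)K^2+C_\delta\|w\|_1^2.$$

Gronwall's lemma and the exponential moment above bound every moment of $\sup K_t/K_s$.

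*Part 3.* Define a bilinear map $\Gamma$ by dividing each nonresonant coefficient of $PB$ by $i(\omega+\omega'-\omega'')$. Here $\omega,\omega'$ are the input frequencies and $\omega''$ is the output frequency. Resonant coefficients are set to zero. Then

$$\Gamma(\mathcal Cf,g)+\Gamma(f,\mathcal Cg)-\mathcal C\Gamma(f,g)=PB(f,g)-b(Pf,Pg). \tag{12}$$

By (6), an input of degree $\ell$ has boundedly many partners, all of degree $\ell+O(1)$. The coefficients are $O(\ell^{-2})$ by (5). The nonzero divisors are at least $c\ell^{-4}$, by rationality. Thus $|\Gamma(f,g)|\le C_j\|f\|_{2+j}\|g\|_{-j}$ for every $j$.

Put $Y=P\xi-\epsilon\Gamma(w,\xi)$. By (12), (5) and Itô's formula,

$$dY=\big(\mathcal LY+b(Pw,Y)\big)dt+\epsilon\,\mathcal E_t\xi\,dt-\epsilon R\,\Gamma(Q\,dW,\xi),\qquad\|\mathcal E_t\|_{H^{-1}\to\mathcal V}\le C(1+\|w_t\|_5)^2.$$

Apply Duhamel's formula from time $s$. The boundary and drift terms are $\epsilon$ times operators controlled by Part 1. The stochastic term is

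$$-\epsilon R\,J_{s,1}\int_s^1J_{s,t}^{-1}\,\Gamma(Q\,dW_t,\Phi_{s,t}\,\cdot\,).$$

This is an Itô integral with values in the Hilbert space of operators $H^{-1}\to\mathcal V$. By the Burkholder–Davis–Gundy inequality,

$$Z^{(s)}:=\epsilon^{-1}\|P\Phi_{s,1}-J_{s,1}P\|$$

has all moments bounded uniformly in $s$ and $\epsilon$. We include $Z^{(0)}+\sum_{j\ge1}j^{-2}Z^{(1/j)}$ in $Z$. ∎

Write $Z_j$ for the same variable on the interval $[j,j+1]$.

**Lemma 7.** *Lemma 5 holds with $J$ in place of $\bar J$, if we first let $\epsilon\to0$ and then $T\to\infty$.*

*Proof.* Apply Itô's formula to $U_{-t}\Gamma(w,w)$, and use (12). This gives

$$\mathbb E\sup_{t\le T}\Big|\int_0^tU_{-s}\big(PB(w,w)-b(Pw,Pw)\big)\,ds\Big|\le C_T\,\epsilon.$$

The maps $b$, $A$ and $Q$ are $U$-equivariant. So $U_{-t}Pw_t$ solves the integral form of (8) up to this error, with the Brownian motion $\bar W=\int U_{-s}P\,dW$.

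Let $x$ be the exact solution with this noise and $x_0=Pw_0$. Localization and Gronwall's lemma show that $U_{-t}Pw_t-x_t$ and $U_{-t}J_{s,t}U_s-\bar J_{s,t}$ tend to zero in probability, uniformly for $s\le t\le T$. Apply Lemma 5 with $\delta/2$ to the pairs $(s,U_{-s}e)$. ∎

## 5. Loops

### 5.1 The loop lemma

Let $L$ be a large integer, and let $\tau=L^{-M}$. The integer $M\ge4$ is fixed in the next lemma. Let $\|\xi_0\|=1$ and $K(\xi_0)\le L$.

Consider Lipschitz paths $a$ on $[0,\tau]$, with values in $E_2\oplus\dots\oplus E_L$, such that

$$a_0=0,\qquad a=0\text{ on }[\tau/2,\tau],\qquad\|a_t\|\le L,\qquad\|\dot a_t\|\le L/(\epsilon\tau).$$

We call a vector *admissible* for $\xi_0$ if, for such a path, it has the form

$$v=\frac1\tau\int_0^\tau U_{\tau-t}\,B(a_t,U_t\xi_0)\,dt.$$

**Lemma 8.** *There are $M$ and $L_0$ such that the following holds for $L\ge L_0$. Let $w_0\in H^{p-3/2}$, $\xi_0$ and an admissible $v$ be deterministic. Let $\Xi$ be a bounded operator from $H^{-1}$ to a Euclidean space, depending measurably on $(w_t)_{t\ge\tau}$. Then the event*

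$$\mathcal S=\Big\{\|w\|_{L^4(0,\tau;H^{p-1})}\le L,\quad|\Xi v|\ge\|\Xi\|/L,\quad|\Xi\xi_\tau|<\epsilon\tau^4\|\Xi\|\Big\}$$

*has probability at most $2L^{-1/2}$.*

*Proof.* Exponents $C$ in $L^C$ below do not depend on $M$. We choose $M$ large compared with all of them.

*The loop.* Let $\chi$ equal 1 on $[0,\tau/2]$ and decrease linearly to 0 at $\tau$. Let $\varsigma$ be the minimum of $\tau$ and the first time $t$ at which $\|w\|_{L^4(0,t;H^{p-1})}=2L$. For $0\le g\le\epsilon\tau^2$, put $d=ga+r$, where

$$\dot r=\mathcal Lr+B(w+\tfrac12\chi d,\,d),\qquad r_0=0.$$

By (5),

$$\tfrac d{dt}\|r\|_{p-1}^2+c\|r\|_p^2\le C\big(\|w\|_{p-1}+\|d\|_{p-1}\big)^2\|d\|_{p-1}^2.$$

Also $\int_0^\varsigma\|w\|_{p-1}^2\le4L^2\tau^{1/2}$. A bootstrap shows that $r$ exists on $[0,\varsigma]$, that $\|d\|_{p-1}\le1$, and that

$$\sup_t\|r_t\|_{p-1}+\|r\|_{L^2H^p}\le gL^C\tau^{1/4}. \tag{13}$$

Direct substitution shows that $w+\chi d$ solves (2) on $[0,\varsigma]$ with the additional force

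$$F=g(\dot a-\mathcal La)+\dot\chi\,d.$$

The process $h=(RQ)^{-1}F\,1_{t\le\varsigma}$ is adapted, and

$$\|h\|_{L^2H}\le C\|F\|_{L^2H^p}\le gL^C/(\epsilon\tau)\le1.$$

Let $w^g$ be the solution driven by $W+\int h\,dt$, and regard $\mathcal S$ as a set of paths. The Girsanov density has second moment at most $e$. By Cauchy–Schwarz,

$$\mathbb P(w\in\mathcal S)^2\le e\,\mathbb P(w^g\in\mathcal S). \tag{14}$$

If $w^g\in\mathcal S$, then $\|w\|_{L^4(0,\varsigma;H^{p-1})}\le L+1$, so $\varsigma=\tau$. Since $\chi(\tau)=0$, it follows that $w^g_t=w_t$ for **all** $t\ge\tau$. In particular, $w^g$ and $w$ give the same operator $\Xi$.

*The displacement.* Work on $\{\varsigma=\tau\}$. Energy estimates and Duhamel's formula give $\|\xi_t\|_1\le2L$ and $\|\xi_t-U_t\xi_0\|\le L^C\tau^{1/2}$ for $t\le\tau$.

Let $\xi^g$ be the tangent vector along $w^g$ starting from $\xi_0$. The difference $\eta=\xi^g-\xi$ solves

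$$\dot\eta=\mathcal L\eta+gB(a,U_t\xi_0)+\big[B(w^g,\eta)+B(\chi r,\xi)+gB(a,\xi-U_t\xi_0)\big].$$

First this gives $\sup_t\|\eta_t\|\le gL^C\tau$. Then, by (5) and (13), the bracket has $L^1H^{-1}$ norm at most $gL^C\tau^{5/4}$. Using $\|(e^{-sA}-1)f\|_{-1}\le s^{1/2}\|f\|$ in Duhamel's formula, we obtain

$$\|\xi^g_\tau-\xi_\tau-g\tau v\|_{-1}\le gL^C\tau^{5/4}.$$

*Disjointness.* Take $g_j=j\epsilon\tau^2/L$ for $j=1,\dots,L$. Suppose $w^{g_i},w^{g_j}\in\mathcal S$ with $i\ne j$. Then

$$|\Xi(\xi_\tau^{g_i}-\xi_\tau^{g_j})|\ge\epsilon\tau^3\|\Xi\|\big(L^{-2}-2L^C\tau^{1/4}\big)\ge2\epsilon\tau^4\|\Xi\|,$$

which contradicts the last condition in $\mathcal S$. So these $L$ events are disjoint. Summing (14) over $j$ gives $L\,\mathbb P(\mathcal S)^2\le e$. ∎

### 5.2 Directions that loops can reach

Let $\Pi$ be the projection onto degrees at least 2, and let $\Pi_2$ be the projection onto $E_2$. For $E=E_2$ or $E=V$, with orthonormal basis $(\phi_i)$, put

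$$\mathcal O_E(\xi)^2=\sum_i\|\Pi\mathcal T_{\phi_i}\Delta^{-1}\xi\|_{-1}^2.$$

This does not depend on the basis.

**Lemma 9.** *There are $c,n_0>0$ such that, for all nonzero $\xi\in H^1$,*

$$\mathcal O_{E_2}(\xi)\ge c\|\xi\|_{-1},\qquad\mathcal O_V(\xi)\ge cK(\xi)^{-n_0}\|\xi\|.$$

*Proof.* Write $\psi=\Delta^{-1}\xi$.

*The space $E_2$.* The quadratic form $\mathcal O_{E_2}^2$ is rotation invariant. By Schur's lemma it suffices to treat $\psi\in E_\ell$. Then

$$\mathcal T_\phi\psi=-(\Delta+\gamma_\ell)\{\phi,\psi\},\qquad \{\phi,\psi\}\in E_{\ell-1}\oplus E_{\ell+1}.$$

For $\ell\ge3$ this gives $\|\Pi\mathcal T_\phi\psi\|_{-1}\ge c\|\{\phi,\psi\}\|$. By isotropy, $\sum_i\{\phi_i,\psi\}^2=c|\nabla\psi|^2$ pointwise, and the bound follows. For $\ell=2$, note that $\{Y_2^2,Y_2^1\}$ is a nonzero multiple of $Y_3^3$.

*The space $V$.* Let $\|\xi\|=1$, so that $\|\psi\|_2=1$, $\|\psi\|_3=K$ and $\|\nabla\psi\|\ge1/K$. Put $\mathcal O=\mathcal O_V(\xi)$. We may assume $\mathcal O\le1$.

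We first remove the projection $\Pi$. For a unit $\phi\in V$, write $\mathcal T_\phi\psi=\Pi\mathcal T_\phi\psi+l$ with $l\in E_1$. The function $\phi$ vanishes to order 4 at the north pole. By (3) and the embedding $H^1\subset L^4$, on the polar cap of radius $r$ we have

$$\|\mathcal T_\phi\psi\|_{L^2(\text{cap})}\le Cr^{5/2}K.$$

Let $\chi_r$ be a standard cutoff to this cap, and put $\mathsf l^2=\int\chi_rl^2\ge cr^4\|l\|^2$. Testing against $\chi_rl$ gives $\mathsf l^2\le Cr^{5/2}K\,\mathsf l+C\mathcal O\|l\|$. Hence $\|l\|\le C(r^{1/2}K+r^{-4}\mathcal O)$. Taking $r=\mathcal O^{2/9}$, or $r\to0$ if $\mathcal O=0$, we get

$$\|\mathcal T_\phi\psi\|_{-1}\le CK\mathcal O^{1/9}.$$

By (3), $-\mathcal T_\phi\psi$ is the pairing of the traceless Hessian and gradient of $\psi$ with the section $(S_\phi,X_{(\Delta+2)\phi})$ of an oriented bundle of rank four. Write $e_1=F(\mu)e^{4i\varphi}$ and $e_2=G(\mu)e^{5i\varphi}$. Here $F$ is even with $F(0)\ne0$, and $G$ is odd with $G'(0)\neq0$. Let $\phi_1,\dots,\phi_4$ be

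$$F\cos4\varphi,\qquad G\sin5\varphi,\qquad F\sin4\varphi,\qquad G\cos5\varphi.$$

At $\mu=\varphi=0$, the functionals $\phi_{\mu\mu}-\phi_{\varphi\varphi},\ \phi_{\mu\varphi},\ \phi_\varphi,\ \phi_\mu$ form a diagonal matrix on these functions. Its entries are $-124F(0)$, $5G'(0)$, $4F(0)$ and $G'(0)$. So the determinant $\rho$ of the four sections is a real analytic function that is not identically zero.

Cramer's rule gives $\rho\nabla\psi=\sum_ic_i\,\mathcal T_{\phi_i}\psi$, with smooth vector fields $c_i$. Pairing with $\rho\nabla\psi$, which is bounded in $H^1$, yields $\|\rho\nabla\psi\|^2\le CK\mathcal O^{1/9}$.

Since $\rho$ is analytic, the set $\{|\rho|\le t\}$ has measure at most $Ct^{c}$. Also $\|\nabla\psi\|_{L^4}\le C$. Therefore

$$1/K\le\|\nabla\psi\|\le Ct^{-1}(K\mathcal O^{1/9})^{1/2}+Ct^{c/4}.$$

Choosing $t$ so that the last term equals $1/(2K)$ finishes the proof. ∎

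**Lemma 10.** *There is $\alpha\in(0,\frac14]$ such that the following holds for large $L$. If $\|\xi_0\|=1$ and $K(\xi_0)\le L^\alpha$, there are admissible vectors $v,v'$, depending measurably on $\xi_0$, with*

$$|Pv|\ge L^{-1/4},\quad\|v\|_{-1}\le L,\qquad\quad|\Pi_2v'|\ge c\|\xi_0\|_{-1},\quad\|v'\|_{-4}\le C\|\xi_0\|_{-1}.$$

*Proof.* Put $K=K(\xi_0)$, $\delta_{E_2}=c$ and $\delta_V=cK^{-n_0}$. By Lemma 9, $\mathcal O_E(U_t\xi_0)\ge\delta_E\|\xi_0\|_{-1}$ for all $t$.

Let $\Pi_{\le D}$ project onto degrees $2,\dots,D$, where $D=\lceil CK/\delta_E\rceil$. Since $\|\mathcal T_\phi\Delta^{-1}\xi\|\le C\|\xi\|$, replacing $\Pi$ by $\Pi_{\le D}$ loses at most half of the lower bound.

Fix a smooth bump $\varrho\ge0$ in $(0,\frac12)$ with integral 1, and set

$$a^i_t=-\frac{\varrho(t/\tau)}{\|\xi_0\|_{-1}}\ \Pi_{\le D}\,\mathcal T_{U_{t-\tau}\phi_i}\Delta^{-1}U_t\xi_0.$$

Then $\|a^i_t\|_{-1}\le C$ and $\|\dot a^i_t\|_{-1}\le C/(\epsilon\tau)$. If $\alpha$ is small, these paths define admissible vectors $v^i$. By (5), $\|v^i\|_{-4}\le C\|\xi_0\|_{-1}$ and $\|v^i\|_{-1}\le CD^4$.

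The vectors $U_{t-\tau}\phi_i$ form an orthonormal basis of $E$. So (4) gives

$$\sum_i\langle v^i,\phi_i\rangle=\frac1{\tau\|\xi_0\|_{-1}}\int_0^\tau\varrho(t/\tau)\sum_i\|\Pi_{\le D}\mathcal T_{U_{t-\tau}\phi_i}\Delta^{-1}U_t\xi_0\|_{-1}^2\,dt\ge\tfrac14\delta_E^2\|\xi_0\|_{-1}.$$

Take the index with the largest term. This gives $v'$ for $E=E_2$. For $E=V$ it gives $v$, provided $\alpha$ is small. ∎

## 6. Proof of Theorem 2(a)

Recall that $N(\xi)=|P\xi|+\epsilon\|\xi\|$, and write $N_t=N(\xi_t)$. We apply Lemma 8 conditionally on the past.

### Step 1. The loss in one unit of time

**Lemma 11.** *Let $\xi_0\in H^1$ be nonzero and $\mathcal F_0$-measurable, and put $\mathcal D=\log^+(N_0/N_1)$. Then*

$$\mathbb E\,\mathcal D^{8/7}\le C\,\mathbb EK_0^2.$$

*Proof.* Normalize $\|\xi_0\|=1$, and put $K=K_0$.

If $|P\xi_0|\ge2\epsilon Z^2$, Lemma 6 gives $|P\xi_1|\ge|P\xi_0|/(2Z)$, so $\mathcal D\le\log(4Z)$. It remains to treat the case $N_0\le3\epsilon Z^2$.

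By Lemma 6(2), $-\log\|\xi_1\|\le Z^2K^2+Z$. So we always have $\mathcal D\le CZ^2K^2$. If $K$ is below a large constant, or if $Z>K^{1/4}$, this gives $\mathcal D\le CZ^{10}$.

Now suppose that $K$ is large and $Z\le K^{1/4}$. Put $L=\lceil K^{1/\alpha}\rceil\ge K^4$, and take $v,v'$ from Lemma 10. The following case distinction is $\mathcal F_0$-measurable.

*Case $\epsilon\le\tau^3$.* Let $\Xi=P\Phi_{\tau,1}$. By Lemma 6(3), $\|\Xi-J_{\tau,1}P\|\le Z\tau$. Hence $c/Z\le\|\Xi\|\le CZ$, and

$$|\Xi v|\ge L^{-1/4}/Z-Z\tau L\ge\|\Xi\|/L.$$

Outside the event $\mathcal S$ of Lemma 8, we get $|P\xi_1|\ge c\epsilon\tau^4/Z$. Thus $\mathcal D\le C\log K$.

*Case $\epsilon>\tau^3$.* Let $t_1=1/K$ and $\Xi=\Pi_2\Phi_{\tau,t_1}$. Use (5) with $r=6$ and $s=-4$. Since $Z^2t_1\le1$, the operators $\Phi_{\tau,t}$ are uniformly bounded on $H^{-4}$ for $t\le t_1$. Duhamel's formula gives

$$|\Xi f-e^{(t_1-\tau)\mathcal L}\Pi_2f|\le CZt_1\|f\|_{-4}.$$

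So $c\le\|\Xi\|\le C$, and $|\Xi v'|\ge c\|\xi_0\|_{-1}\ge c/K\ge\|\Xi\|/L$.

Outside $\mathcal S$, we get $\|\xi_{t_1}\|\ge c\epsilon\tau^4\ge c\tau^7$. By Lemma 6(2), $\int_0^{t_1}K_t^2\,dt\le C\log K$. So some $s\le t_1$ has $K_s^2\le CK\log K$. Applying Lemma 6(2) from time $s$ gives

$$\mathcal D\le CZ^2K\log K\le CK^{7/4}.$$

Altogether,

$$\mathcal D\le C\big(Z^{10}+K^{7/4}+K^{5/2}1_{\mathcal S}\big),\qquad\mathbb P(\mathcal S\mid\mathcal F_0)\le2K^{-2}.$$

Raise this to the power $8/7$ and take expectations. ∎

### Step 2. The mean frequency is bounded uniformly in $\epsilon$

Fix a deterministic smooth $\xi_0\ne0$. Put

$$\mathsf f(t)=\mathbb E\log N_t,\qquad k_n=\frac1n\int_0^n\mathbb EK_t^2\,dt.$$

Both are finite by Lemma 6. Since $N_t\le2\|\xi_t\|$, Lemma 6(2) gives

$$\mathsf f(t)\le C(1+t)-\int_0^t\mathbb EK_s^2\,ds.$$

By Lemma 11 and Hölder's inequality,

$$-Ck_n^{7/8}\le\frac1n\int_0^n\big(\mathsf f(t+1)-\mathsf f(t)\big)\,dt=\frac1n\Big(\int_n^{n+1}\mathsf f-\int_0^1\mathsf f\Big)\le C-k_n+\frac{C_\epsilon}n.$$

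Hence $\limsup_nk_n\le C$, with $C$ independent of $\epsilon$.

Fix an integer $T$. Move the origin of time to an independent uniform point of $[0,n]$. The process $w$ remains stationary, and the new $\xi_0$ is $\mathcal F_0$-measurable. For $n\ge n(\epsilon,T)$,

$$\mathbb EK_j^2\le C\qquad(j=0,\dots,T). \tag{15}$$

For the shifted process,

$$\limsup_{n\to\infty}\frac1T\,\mathbb E\log\frac{N_T}{N_0}=\limsup_{n\to\infty}\frac1{nT}\Big(\int_n^{n+T}\mathsf f-\int_0^T\mathsf f\Big)\le\lambda_1. \tag{16}$$

### Step 3. Errors do not cancel the growth

Assume $\Lambda>0$, and fix a small $\delta>0$. Take $T$ large, then $\epsilon$ small, then $n$ large. Put $L=\lceil e^{\delta T}\rceil$ and $\tau=L^{-M}$.

For $0\le j<T$, let $\Xi_j=P\Phi_{j+\tau,T}$. If $K_j\le T$, let $v_j$ be the vector $v$ that Lemma 10 gives for $\xi_j/\|\xi_j\|$, and let $\mathcal S_j$ be the corresponding event of Lemma 8. Otherwise let $v_j$ be a fixed unit vector of $V$, and let $\mathcal S_j$ be empty.

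Let $G$ be the event on which the following three conditions hold.

- **(i)** $K_j\le T$ and $Z_j\le T$ for all $j<T$.
- **(ii)** No $\mathcal S_j$ occurs.
- **(iii)** The conclusion of Lemma 7 holds, with $\delta/10$, for these pairs: a fixed basis of $\mathcal V$ at all times $j$ and $j+\tau$; the direction of $Pv_j$ at time $j+\tau$; and the direction of $P\xi_0$ at time 0, if $P\xi_0\neq0$.

By (15) and Chebyshev's inequality, (i) fails with probability $O(1/T)$. Condition (ii) fails with probability at most $2TL^{-1/2}$. Together with Lemma 7, this shows that $\mathbb P(G^c)$ can be made arbitrarily small.

Work on $G$. Iterating Lemma 6(3) gives

$$\|\Xi_j-J_{j+\tau,T}P\|\le C_T\,\epsilon.$$

For small $\epsilon$, condition (iii) and Lemma 10 then give

$$L^{-1/8}e^{\Lambda(T-j)}\le\|\Xi_j\|\le L^{1/8}e^{\Lambda(T-j)},\qquad|\Xi_jv_j|\ge L^{-3/8}e^{\Lambda(T-j)}.$$

So the first two conditions defining $\mathcal S_j$ hold. By (ii), the third must fail. Since $\Xi_j\xi_{j+\tau}=P\xi_T$, we obtain

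$$\epsilon\|\xi_j\|\,e^{\Lambda(T-j)}\le L^{4M+1}|P\xi_T|\qquad(0\le j<T). \tag{17}$$

On the other hand,

$$P\xi_T=J_{0,T}P\xi_0+\sum_{j<T}J_{j+1,T}\big(P\Phi_{j,j+1}-J_{j,j+1}P\big)\xi_j.$$

By Lemma 6(3), (i) and (iii), the $j$-th summand has norm at most $TL^{1/8}e^{\Lambda(T-j)}\epsilon\|\xi_j\|$. Estimate (17) bounds this in terms of $|P\xi_T|$. Hence

$$L^{-1/8}e^{\Lambda T}|P\xi_0|\le|J_{0,T}P\xi_0|\le\big(1+T^2L^{4M+9/8}\big)|P\xi_T|.$$

Combining this with (17) for $j=0$ gives $e^{\Lambda T}N_0\le L^{4M+2}N_T$. Thus

$$\frac1T\log\frac{N_T}{N_0}\ge\Lambda-(4M+3)\delta\qquad\text{on }G.$$

### Step 4. Conclusion

By Lemma 11, (15) and Minkowski's inequality, $T^{-1}\log^+(N_0/N_T)$ is bounded in $L^{8/7}$, uniformly in $T$ and $\epsilon$. Therefore

$$\frac1T\,\mathbb E\log\frac{N_T}{N_0}\ge\big(\Lambda-(4M+3)\delta\big)\,\mathbb P(G)-C\,\mathbb P(G^c)^{1/8}.$$

Use (16), and let in turn $n\to\infty$, $\epsilon\to0$, $T\to\infty$ and $\delta\to0$. We obtain

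$$\liminf_{\epsilon\to0}\lambda_1\ge\Lambda(R).$$

Undoing the rescaling of time proves Theorem 2(a). Together with Theorem 2(b), this proves Theorem 1. ∎
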